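# Multiple points of 1-cycles and the Gromov–Witten/stable pairs correspondence in families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gromov–Witten/stable pairs descendent correspondence for all smooth quasi-projective families of threefolds, as an identity in the homology of the relative Chow variety. No positivity is assumed. This proves Pandharipande's conjectures for families and, for quasi-projective families over a smooth base, Pardon's form of the MNOP conjecture.

The proof is an induction on the largest multiplicity of a 1-cycle. A weighted deformation to the normal cone localizes the difference of the two theories to toric vertices and families of local curves. Local curves are treated by twisting their normal bundle until a dimension count applies.

## 1. Introduction

### 1.1. Descendent classes in families

Let $X\to B$ be a smooth quasi-projective morphism of relative dimension three, and fix $\xi\in A_*(B)$. The base may be a quotient stack, so equivariant theories are included. Let $P_n$ be the space of stable pairs of Euler characteristic $n$ on the fibres [PT]. Let $\overline M'_g$ be the space of genus $g$ stable maps to the fibres, with possibly disconnected domain and no contracted connected component. Virtual pullback of $\xi$ gives both spaces a virtual class.

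For a section $p$ of $X\to B$, the insertion $\tau_k(p)$ has a meaning in each theory. For pairs it is the localized Chern character $\mathrm{ch}_{k+2}(\mathbf Lp^*\mathbb F)$ of the universal sheaf. For maps it adds a marking, constrains it to $p$ by refined pullback, and inserts $\psi^k$.

Fix sections $p_1,\dots,p_\ell$ and positive integers $\alpha_1,\dots,\alpha_\ell$, and put $\tau_\alpha=\prod_i\tau_{\alpha_i-1}(p_i)$. Pandharipande and Pixton [PP1] constructed a universal matrix with entries $\widetilde{\mathsf K}_{\alpha,\hat\alpha}\in\mathbb Q[i,c_1,c_2,c_3]((u))$, indexed by nonempty partitions. Their correspondence rule is

$$\overline{\tau_\alpha}=\sum_{P}\ \prod_{I\in P}\ \Delta_I\sum_{\hat\alpha}\widetilde{\mathsf K}_{\alpha_I,\hat\alpha}\prod_j\tau_{\hat\alpha_j-1}(p_I).$$

Here $P$ runs over the set partitions of $\{1,\dots,\ell\}$, and $\Delta_I$ is the refined pullback of the small diagonal by $(p_i)_{i\in I}$. On its support these sections have a common value $p_I$, and we substitute $c_k=c_k(p_I^*T_{X/B})$. The rule preserves degrees.

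Let $Z(X/B)$ be the space of effective 1-cycles in the fibres which have proper support and pass through every $p_i$. Let $d$ be the degree of $\omega_{X/B}^{-1}$ on the cycle. Pushing forward to $Z(X/B)$, we define

$$\mathsf{PT}=(-q)^{-d/2}\sum_nq^n\,\big(\tau_\alpha\cap[P_n]^{\rm vir}\big),\qquad
\mathsf{GW}=(-iu)^{d}\sum_gu^{2g-2}\,\big(\overline{\tau_\alpha}\cap[\overline M'_g]^{\rm vir}\big).$$

Two such series *match* if the first is the expansion of a rational function of $(-q)^{1/2}$ which becomes the second under $(-q)^{1/2}=e^{iu/2}$.

**Theorem 1.1** (Theorem 8.1)**.** *For all $X\to B$, $\xi$, $p_i$ and $\alpha_i$, the series $\mathsf{PT}$ and $\mathsf{GW}$ match in the Borel–Moore homology of every open subset of finite type of $Z(X/B)$.*

### 1.2. Invariants of families

Pushing forward to the base proves Conjectures I–III of [Pan], together with the rationality on which they depend. We use the notation of that paper.

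**Corollary 1.2.** *Let $X\to B$ be a smooth projective family of threefolds over an irreducible variety, and let $\beta$ be a fibre class. For every $\gamma\in H^*(X\times_B\dots\times_BX)$, the following series match in $H_*(B)$:*
$$(-q)^{-d_\beta/2}\,\mathsf Z_{\mathsf P}\big(\tau_{\alpha_1-1,\dots,\alpha_\ell-1}(\gamma)\big)_\beta,\qquad(-iu)^{d_\beta}\,\mathsf Z'_{\mathsf{GW}}\big(\overline{\tau_{\alpha_1-1,\dots,\alpha_\ell-1}(\gamma)}\big)_\beta .$$

Pardon [Par] conjectured that the two theories agree on all cohomological constraints coming from the cycle space of a family. The case $\ell=0$ gives this for smooth bases.

**Corollary 1.3.** *Pardon's conjecture holds for every smooth quasi-projective family of threefolds over a smooth variety.*

We do not treat arbitrary relative or logarithmic boundaries, and we do not claim the identity in Chow groups.

### 1.3. Proof of the main theorem

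Consider the cycles whose multiplicity is at most $m$ at every point. We attach a well-ordered invariant to their $m$-fold locus (Section 4). By induction, the difference of the two theories is supported on the closed stratum $S$ where this invariant is largest.

There is no torus action with which to compute this difference, so we enlarge the problem until one appears. A weighted deformation to the normal cone of the $m$-fold locus embeds the cycle space in a larger one, whose closed stratum is $S\times[\mathbb A^1/\mathbb G_m]$ (Section 5). The homology of this stratum has no torsion over the equivariant parameter. The difference is therefore detected by localization.

At the fixed points the threefold breaks into toric pieces, local curves, and a piece on which the cycle has multiplicity less than $m$ (Section 6). The deformation creates double divisors, so we prove the theorem for nodal threefolds. It also creates isolated quotient singularities, which are removed in Appendix A.

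### 1.4. Local curves

In the stable pairs theory of $\mathrm{Tot}_C(L_1\oplus L_2)$, the degrees of the $L_i$ enter only as exponents of invertible universal series [Mon]. The same holds in Gromov–Witten theory, through the operators which change the level [BP]. Bundles of large degree thus determine all the others.

We use this principle in families (Section 7). Twisting the bundle $h$ times at a point raises the virtual dimension by $2mh$. It raises the dimension of the locus of $m$-fold sections by at most $2h$. For $m\ge2$ and $h$ large, this locus cannot support the difference of the two theories.

### 1.5. The Gromov–Witten/stable pairs correspondence

The correspondence originates in [MNOP]. It was proved for local curves in [BP, OP], and for toric threefolds in [MOOP] and, with descendents, in [PP1]. Fano and Calabi–Yau complete intersections are treated in [PP2], and toric pairs in [MR2].

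For families, Pandharipande and Tseng [PTs] treated $\mathbb C^2$ times the universal curve. Pardon [Par] treated primary insertions for cycles whose components all have nonnegative Chern number. His argument uses transversality and a dimension count. In families, curves of negative Chern number cannot in general be perturbed away, and their multiples exceed the virtual dimension. Theorem 1.1 covers these curves. The enumerative input is the toric correspondence and the degree one theory of local curves.

Several ideas come from elsewhere. Detecting a class on a stratum with a $\mathbb G_m$ stabilizer is the method of Atiyah and Bott [AB], in the form of [HL]. Our weights are those of maximal contact, as in [ATW]. Nesterov [Nes] uses bubbling to compare Hilbert schemes with symmetric products, and asks whether wall-crossing can reduce the correspondence to local curves. The passage from descendents to boundary conditions follows [PP1].

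### Conventions

We work over $\mathbb C$. A *base* is the quotient of an algebraic space of finite type, not necessarily separated, by a linear algebraic group. It carries a fine logarithmic structure, possibly trivial. Homology means Borel–Moore homology with complex coefficients. Cycle spaces have their weakly normal structure, and we restrict to open subsets of finite type. We write $\Theta=[\mathbb A^1/\mathbb G_m]$ and $\mathbf T=\mathbb G_m^3$.

## 2. Nodal threefolds

### 2.1. Cycles

**Definition 2.1.** A *nodal threefold* over a base $B$ is a quasi-projective logarithmic morphism $X\to B$ which is étale locally of the form $\mathbb A^2\times\mathcal C$. Here $\mathcal C$ is either $\mathbb A^1_B$, with coordinate $z$, or the log smooth curve $\{z_+z_-=t\}$.

We write $x=(x_1,x_2)$ for the coordinates on $\mathbb A^2$. The points with $z_+=z_-=0$ are *nodes*, they form the *double locus*, and $t$ is their *length*. The labelling $\pm$ of the two sides is fixed globally. Marked sections avoid the double locus.

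In the definition of $Z(X/B)$ we now impose two more conditions. No component of the cycle lies in the double locus. At each node, the two sides of the cycle have the same intersection number with the double locus. This number is the *multiplicity* at the node. At other points, multiplicity has its usual meaning.

Suppose a cycle has multiplicity $m$ at a point. Choose a chart there in which it has degree $m$ over $\mathcal C$. Nearby cycles are then $m$-valued analytic sections $\phi_1,\dots,\phi_m$, determined by their power sums
$$P_\gamma=\sum_i\phi_i^\gamma,\qquad\gamma\in\mathbb N^2,\quad1\le|\gamma|\le m .$$
These are holomorphic on $\mathcal C\times_BZ(X/B)$, since their Taylor coefficients are contour integrals away from the node. Cycles with bounded power sums have convergent subsequences. Multiplicity is upper semicontinuous.

### 2.2. Virtual classes

Call $X$ *split* if its double locus is a disjoint union of closed subsets $E_1,\dots,E_n$, and the length along $E_j$ is a global section $t_j$ of the characteristic monoid of $B$.

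Let $\mathfrak T\to\Theta$ be the stack of expansions of a node, which is flat over $\Theta$ [Li1, ACFW]. An expansion changes nothing away from the double locus. We can therefore expand along the $E_j$ independently, over $\mathfrak T_B=B\times_{\Theta^n}\mathfrak T^n$. We use stable maps [Li1, Li2, AF] and stable pairs [LW], [MPT, §3.9] on these expansions. We keep only those whose image cycle has proper support and no component in the double locus.

These references are written for a projective family over a curve, with one separating divisor. Their constructions apply over our cycle spaces for the following reasons.

* *Limits.* Over a discrete valuation ring on which the cycle extends, the closure of the support is proper. The limit is the usual one away from the finitely many nodes on the special cycle. The procedure which finds the stable expansion involves only neighbourhoods of these nodes.
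* *Boundedness.* Inserted components carry only fibre classes. Each has a positive *weight*. For pairs this is the excess of $\chi$ over that of a union of fibres. For maps it is $2g-2$ plus the number of contact points. Fixing $n$ or $g$ bounds the total weight.
* *Obstructions.* The obstruction theories relative to the stack of expansions are computed on a neighbourhood of the support, and they commute with base change.

The moduli spaces are thus proper over the cycle space, and virtual pullback [Man] defines $\mathsf{PT}$ and $\mathsf{GW}$. As operations on $\xi$, they commute with proper pushforward, flat pullback and Gysin maps.

**Lemma 2.2.** *The classes $\mathsf{PT}$ and $\mathsf{GW}$ are unchanged if we*

1. *subdivide the nodes of $E_j$ according to a factorization $t_j=t't''$, or*
2. *replace $E_j=E'\sqcup E''$ by the two subsets $E'$ and $E''$.*

*Proof.* Let $\mathfrak T^w$ be the stack of expansions with a positive weight on each inserted component. Weights add under smoothing and are forgotten on the original components.

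In (1), compare $\mathfrak T^w\times_\Theta\Theta^2$ with the stack of weighted expansions containing the given subdivision, whose component may have weight zero. In (2), compare $\mathfrak T^w\times_\Theta\mathfrak T^w$ with the stack of expansions weighted in $\mathbb N^2\setminus0$. In each case the second stack superimposes two subdivisions of an interval. It is therefore a proper birational toric modification of the first. Both are flat over $\Theta^2$, respectively $\Theta$, so the flat pullbacks of $\xi$ correspond under pushforward.

On a component of weight zero, a stable pair is pulled back from the double locus. Hence the two spaces of pairs form a cartesian square over this modification. Their obstruction theories agree, because the contraction $\pi$ of these components satisfies $R\pi_*\mathcal O=\mathcal O$. Virtual pullback commutes with proper pushforward, which proves the lemma for pairs. For maps, all these spaces push forward to the space of logarithmic stable maps with the same virtual class [AMW, AW]. ∎

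Call $X$ *ordered* if there are global sections $t_1\mid t_2\mid\dots\mid t_n$ such that every length is locally one of them. Subdividing each node of length $t_j$ at $t_1,\dots,t_{j-1}$ gives a split family, with lengths $t_i/t_{i-1}$. We define the classes of $X$ by pushing forward from it.

Every nodal threefold becomes ordered after a projective surjective base change. Indeed, a logarithmic blow-up provides a global free chart [ACMW, §4]. The lengths are then finitely many monomials, which a further blow-up orders. Any $\xi$ lifts along such a base change. After a blow-up, two chains lie in a common chain, so by Lemma 2.2 the classes do not depend on the chain. By the same lemma, the two definitions agree when $X$ is both split and ordered.

### 2.3. Relative classes

We also use classes relative to divisors $D$ which are smooth over $B$ and disjoint from the double locus and the marked sections. Every such $D$ will have fibre $\mathbb A^2$ or $\mathbb P^2$. It will be associated, together with its normal bundle, to a $\mathbf T$-torsor.

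Let $\mathsf F(D)$ be the $\mathbf T$-equivariant cohomology of the Hilbert scheme of $m$ points of the fibre. Through the Nakajima basis, its elements are boundary conditions in both theories. We multiply the Gromov–Witten class with boundary condition $\mu$ by $(-iu)^{\ell(\mu)-|\mu|}$.

Suppose an open and closed part of the double locus is flat over $B$. By Lemma 2.2 we may expand it independently of the rest. The degeneration formulas [Li2, LW] then cut $X$ along it, and the classes of a disjoint union are products. With our normalizations, the gluing rule is the same in both theories [PP1, §1.2].

### 2.4. The defect

The *defect* is the pair $(\mathsf{PT},\mathsf{GW})$, regarded as one homology class with coefficients in the vector space
$$\big(\mathbb C((q^{1/2}))\oplus\mathbb C((u))\big)\big/\,\mathbb C(q^{1/2}).$$
It vanishes exactly when the series match. If it vanishes on an open subset, it is pushed forward from the closed complement.

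## 3. Toric computations

### 3.1. States

**Theorem 3.1** ([MOOP, MPT, PP1])**.** *The $\mathbf T$-equivariant relative series of the following pairs match, for all boundary conditions.*

* *(a) $\mathrm{Tot}_{\mathbb P^1}(\mathcal O(k)^{\oplus2})$ relative to both invariant fibres, or relative to one with descendents at the origin of the other.*
* *(b) The cap $\mathbb P(\mathcal O\oplus N)\to D$ in fibre classes, relative to one section and with descendents supported on the other. Here $D$ is $\mathbb A^2$ or $\mathbb P^2$.*
* *(c) $\mathbb P^3$ relative to the plane at infinity, with descendents at the origin, counting only the fixed cycles on the three coordinate axes.*

The cited papers prove the correspondence for the capped descendent vertex and the capped edge. Relative capped localization expresses (a)–(c) through these, by the same formula in both theories.

Take a pair of type (a) or (c), and a cocharacter $\chi$ of $\mathbf T$. Suppose that intersection with the boundary embeds the $\chi$-fixed cycles of degree $m$ as a closed subset of the symmetric products. By virtual localization [GP], each theory then pushes forward to an element of $\mathsf F(D)$ or $\mathsf F(D)^{\otimes2}$, which we call its *state*. Its coefficients are functions of $s\in\operatorname{Lie}\mathbf T$, regular at $\chi$. After localization, gluing this pair to another threefold imposes its state as a boundary condition.

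**Lemma 3.2.** *All Taylor coefficients at $\chi$ of the two states match.*

*Proof.* By Theorem 3.1, corresponding coordinates of the two states expand one fraction $F/G$, with $F,G\in\mathbb C(q^{1/2})[s]$. The stable pairs coordinate solves $Gf=F$ in $\mathbb C((q^{1/2}))[[s-\chi]]$. By faithful flatness there is a solution in $\mathbb C(q^{1/2})[[s-\chi]]$. Solutions are unique, so it equals both coordinates. ∎

For a $\mathbf T$-torsor on an algebraic space $J$, we substitute for $s$ the sum of $\lambda\chi$ and the Chern classes of the torsor. The latter are nilpotent, so we obtain matching states over $H^*(J)[\lambda^{\pm1}]$.

### 3.2. From descendents to boundary conditions

Let $V$ be an open set of cycles meeting each of several disjoint divisors $D_j$ properly, in $m$ points. Insertions $\tau_k(\gamma)$ with $\gamma$ supported on $D_j$ are obtained from marked sections. One changes base to $D_j$, inserts $\tau_k$ at the tautological section, caps with $\gamma$, and pushes forward from the incidence locus, which is finite over $V$. This turns our rule $\overline{\tau_\alpha}$ into that of [PP1].

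**Lemma 3.3.** *There is a finite set of products of such insertions, depending only on $m$ and the fibres of the $D_j$, with the following property. If the absolute classes with these extra insertions match on $V$, then the classes relative to the $D_j$ match on $V$. The same holds for localized classes.*

*Proof.* Degenerate to the normal cone of $D=D_j$. The absolute classes are obtained from the relative ones by the matrix of the cap in Theorem 3.1(b). Its entries are homogeneous polynomials in $s$, since the moduli spaces of the cap are proper over their boundary values.

In lowest order in $q$, the space of pairs on the cap is $\mathrm{Hilb}^m(D)$. The insertions become the tautological classes, which generate $\mathsf F(D)$ [ES]. Choose products which form a homogeneous basis. The resulting square matrix has a nonzero determinant of degree zero in $s$. Its inverse therefore has entries in $\mathbb C(q^{1/2})[s]$, and it is the same in both theories. ∎

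## 4. Points of maximal multiplicity

### 4.1. Ends

Fix $m\ge1$. Let $\zeta$ be a cycle with all multiplicities at most $m$, and let $\Sigma=\Sigma(\zeta)$ be its locus of multiplicity $m$. In a chart at a point of $\Sigma$, let $\bar\phi$ be the mean of the $\phi_i$. A node has two sides, and we regard a smooth point as having one. On each side put
$$\delta=\min_i\ \operatorname{ord}_z(\phi_i-\bar\phi)\ \in\ \tfrac1{m!}\mathbb Z_{>0}\cup\{\infty\}.$$

If $\delta=\infty$, the cycle on this side is $m$ times a smooth curve. Otherwise we call the side an *end* of *order* $\delta$. Thus $\Sigma$ is a disjoint union of three kinds of pieces:

* proper nodal curves, possibly with ends at some nodes of $X$;
* isolated nodes, each with two ends;
* isolated smooth points, each with one end of order $\delta\ge1$.

Choose a positive integer $a$ such that $w=a/\delta$ is an integer for every end, and put $w=0$ if $\delta=\infty$. Give weight $a$ to $x-\bar\phi$, and weight $w$ to the coordinate $z$ of each side. Let $\mathcal F^\zeta_n$ be the ideal generated by the monomials of weight at least $n$.

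These ideals do not depend on the chart. Define the contact of a smooth arc $\Gamma$ with $\zeta$ as the minimum of $\operatorname{ord}I_\Gamma/\operatorname{ord}z$ over the branches of $\zeta$. This number is intrinsic. An arc $x=f(z)$ has contact $\min_i\operatorname{ord}(\phi_i-f)\le\delta$, with equality exactly when $\operatorname{ord}(f-\bar\phi)\ge\delta$. So $\delta$ is the maximal contact, and all arcs of maximal contact give the same ideals. At a smooth point with $\delta=1$, the ideals are powers of the maximal ideal.

### 4.2. The invariant

Let $\mathcal H$ be a line bundle on $X$ with positive degree on each irreducible curve of $\Sigma$. Define
$$\mathrm{inv}(\zeta)=\Big(\deg_\Sigma\mathcal H,\ \ \#\{\text{isolated nodes}\},\ \ \sum_{\text{ends}}(m!\,\delta)^2,\ \ \#\{i:p_i\in\Sigma\}\Big)\in\mathbb N^4 ,$$
and order $\mathbb N^4$ lexicographically.

**Lemma 4.1.** *The function $\mathrm{inv}$ is upper semicontinuous. Over a level set $S$, the curves of $\Sigma$ form a flat family, the ends form a finite étale cover with locally constant orders, and marked points on $\Sigma$ stay on $\Sigma$. The ideals $\mathcal F_n^\zeta$ form a filtration on $X_S$ with the same local description.*

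*Proof.* Cover $\Sigma(\zeta)$ by charts, and let $\zeta'$ be close to $\zeta$. A curve of $\Sigma(\zeta')$ is the graph of $\bar\phi$ over a component of $\mathcal C$ on which all sheets coincide. So these curves specialize to a subcurve of $\Sigma(\zeta)$, and the first entry cannot increase.

Suppose it is constant. A node joining a curve to an end cannot then be smoothed, and it stays in $\Sigma$. Isolated nodes of $\Sigma(\zeta')$ occur only near those of $\Sigma(\zeta)$, with at most one near each. So the second entry cannot increase.

Suppose it is also constant. Let $\bar P_\gamma$ be the power sums of the $\phi_i-\bar\phi$, and take a general linear combination of the $\bar P_\gamma^{\,m!/|\gamma|}$. It vanishes to order exactly $m!\,\delta$ at an end of $\zeta$, and to order at least $m!\,\delta'$ at each nearby end of $\zeta'$. Counting zeros gives $\sum\delta'\le\delta$. So the third entry cannot increase, and it is constant only if each end has exactly one nearby end, of the same order.

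In that case $\Sigma$ varies continuously, and the last entry is semicontinuous. Finally, $\bar\phi$ and the positions of the ends are holomorphic on the weakly normal space $S$. ∎

### 4.3. The induction

A *family of local curves* is an ordered nodal threefold $\mathrm{Tot}_C(N)\to J$. Here $C\to J$ is a family of connected proper nodal curves, and $N$ has rank two. It is taken relative to the fibres over disjoint smooth sections $e_1,\dots,e_k$, and its marked sections lie on the zero section, away from the $e_j$.

Let $\mathbb G_m$ scale $N$, with equivariant parameter $\lambda$. The only fixed cycle of degree $m$ is the $m$-fold zero section. Localization therefore gives classes in $H_*(J)((\lambda^{-1}))$.

We prove the following statements together.

* $\mathbf A(m)$: for every ordered nodal threefold, the defect vanishes on the cycles with all multiplicities at most $m$.
* $\mathbf L(m)$: for every family of local curves, the localized classes of degree $m$ match.

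We also need restricted versions, for $c\in\mathbb N$. In both, any two marked sections are required to be equal or disjoint.

* $\mathbf A(m,c)$ concerns only the open set where $\mathrm{inv}$ is defined, $\deg_\Sigma\mathcal H\le c$, and every connected curve of $\Sigma$ has an end.
* $\mathbf L(m,c)$ concerns only families with $k\ge1$ and a relatively ample line bundle on $C$ of degree at most $c$.

By convention, $\mathbf A(m,\infty)=\mathbf A(m)$ and $\mathbf L(m,\infty)=\mathbf L(m)$.

By equivariant approximation and proper pushforward, it suffices to prove each statement for the fundamental class of an integral algebraic space. We may also replace this space by an alteration.

## 5. Weighted deformation

Let $B$ be an integral algebraic space, and let $X\to B$ be ordered. After blowing up $B$, we may assume that $X$ has a flat projective compactification $\overline X$. Let $V$ be an open set of cycles on which $\mathrm{inv}$ is defined. Let $S\subset V$ be the closed subset where $\mathrm{inv}$ attains its maximum, which we assume is nonzero. Choose one weight $a$ for all of $S$.

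Write $\epsilon$ for the tautological section of the line bundle $L$ on $\Theta$, and put $\lambda=c_1(L)$.

### 5.1. Weighted centres

Let $T\to B\times\Theta$ be a morphism for which $\epsilon$ is not a zero divisor. A *weighted centre* is a filtration $\mathcal F_\bullet$ of $\mathcal O_{X_T}$ by ideals, with the following properties.

* The subscheme defined by $\mathcal F_1$ is proper over $T$.
* Near each of its points there is a chart in which $\mathcal F_n$ is generated by the monomials of weight at least $n$ in $\epsilon,x,z$, of weights $1,a,w$.
* At a node, $t=\epsilon^{w_++w_-}t'$ for a function $t'$ on $T$.

Adjoining $\epsilon$ to the filtration of Lemma 4.1 gives a weighted centre over $S\times\Theta$.

Let $\mathcal R=\bigoplus_{n\in\mathbb Z}\mathcal F_n$, and let $\sigma$ be the element $1$ in degree $-1$. In a chart, $\mathcal R$ is generated by $\sigma,x',z',\epsilon'$, where
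$$x=\sigma^ax',\qquad z=\sigma^wz',\qquad\epsilon=\sigma\epsilon',\qquad z'_+z'_-=t'\epsilon'^{\,w_++w_-}.\tag{5.1}$$
In particular it is flat over $T$. Put $\mathcal G=\mathcal R/\sigma$ and $\bar{\mathcal G}=\mathcal G/\epsilon'$. Over a point with $\epsilon=0$ we have
$$\mathcal R=(\mathcal R/\epsilon')\times_{\bar{\mathcal G}}\mathcal G.\tag{5.2}$$
The first factor is the Rees algebra of the filtration $\bar{\mathcal F}$ induced on the fibre of $X$.

**Lemma 5.1.** *There is an integral quotient stack $\widetilde B\to B\times\Theta$ which equals $B$ over $\epsilon\ne0$ and carries a weighted centre. The centre over $S\times\Theta$ is pulled back along a morphism $S\times\Theta\to\widetilde B$. Isomorphisms of points of $\widetilde B$ are isomorphisms of their images in $B\times\Theta$ together with isomorphisms of the algebras $(\mathcal R,\sigma,\epsilon')$.*

*Proof.* Fix $n_0$ larger than $a$ and twice every $w$. Over $B\times\Theta$, consider the stack of flat coherent sheaves $\mathcal R_0=\mathcal O,\mathcal R_1,\dots,\mathcal R_{n_0}$ on $\overline X$, equipped with maps $\sigma,\epsilon'$ satisfying $\sigma\epsilon'=\epsilon$ and with a compatible truncated multiplication. Its open substacks of finite type are quotient stacks, by the Quot construction. Over $\epsilon\ne0$ it is $B$. The closure of $B$ in it receives a morphism from $S\times\Theta$. We show that the universal object is a weighted centre near the image, and take this neighbourhood together with $B$ as $\widetilde B$.

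On the closure, flatness makes $\sigma$ injective, so the $\mathcal R_n$ are ideals $\mathcal F_n$. Work at a point of the image, with maximal ideal $\mathfrak m$. Lift the generators $x',z'$ of the fibre to $x\in\mathcal F_a$ and $z\in\mathcal F_w$. These are coordinates, and by Nakayama's lemma the $\mathcal F_n$ are the required monomial ideals.

At a node, the relation in the fibre lifts to an equation $z_+z_-=g$ for $X$, with $g\in\mathfrak m\mathcal F_{w_++w_-}$. Terms of $g$ divisible by $z_\pm$ can be absorbed successively into $z_\mp$ without lowering weights. In the completion we may therefore assume $g=g(x)$. The double locus is smooth over $\{t=0\}$, so $g$ is a unit times $t$. Setting $x=0$ shows that $\epsilon^{w_++w_-}$ divides $t$.

Modulo $t$, the ideals $(z_\pm)$ define the two sides. So the $z_\pm$ are unit multiples of the logarithmic coordinates, which therefore have the required weights. All these conditions persist on a neighbourhood. ∎

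### 5.2. The deformed threefold

Let $W\subset\operatorname{Proj}\bigoplus_{n\ge0}\mathcal F_n$ be the union of the following open sets:

* the complement of the centre;
* the *inner chart* $\epsilon'\ne0$;
* for each end, the *far chart* $z'\ne0$.

For an isolated smooth point of order $1$ we also include $x_1'\ne0$ and $x_2'\ne0$. This union is independent of the coordinates. At a node, $z_\pm$ is defined up to a unit. At a smooth point with $\delta>1$, the element $z'$ spans the lowest positive degree of $\bar{\mathcal G}$.

The inner chart is smooth or has a node of length $t'$. In a far chart we have $z=\sigma^w$ and $x=\sigma^a\hat x$, so the chart is
$$\big(\mathbb A^2_{\hat x}\times\{\sigma\epsilon'=\epsilon\}\big)/\mu_w .$$
If $\delta$ is an integer, then $\mu_w$ fixes $\hat x$, and this is an ordinary nodal chart. Otherwise it is ordinary away from the origin, which we call a *twisted point*. We adjoin $\epsilon$ and the $t'$ to the logarithmic structure. Then $W\to\widetilde B$ is a nodal threefold away from its twisted points.

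Over $\epsilon=0$, the *outer part* $\{\epsilon'=0\}$ meets the *inner part* $\{\sigma=0\}$ along one *far divisor* for each end. When all $t'$ at the ends vanish, the inner part consists of an affine plane bundle over the curves of the centre and one *bubble* for each end. The bubble is $\mathbb P^3$ for a smooth point of order $1$. Otherwise it is $\mathrm{Tot}(\mathcal O(\delta)^{\oplus2})$ over an orbifold projective line with coordinate $z'$.

To extend the marked sections, we replace $\widetilde B$ by the closure of $B$ in the $\ell$-th fibre power of the smooth locus of $W$. By Lemma 4.1, the map from $S\times\Theta$ lifts. We discard the connected components of $\{\epsilon=0\}$ which miss its image. Every remaining centre then has the numerical data $\mathrm{inv}(S)$.

### 5.3. The closed stratum

Let $\widetilde V$ be the open set of cycles on $W$ whose image in $X$ lies in $V$ and which, if $\epsilon=0$, satisfy two conditions:

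* the degree on each inner component is $m$;
* on each far divisor, the $m$ points are not all equal.

For fractional $\delta$, these points are taken in the chart $\mathbb A^2_{\hat x}$. Multiplicities along the far divisors are then less than $m$, so $\mathrm{inv}$ is defined on $\widetilde V$ using the pullback of $\mathcal H$.

The tautological cycle over $S$ extends over $S\times\Theta$. In coordinates with $\bar\phi=0$, its sheets are $x'=\epsilon^{-a}\phi_i(\epsilon^wz')$. At $\epsilon=0$ they become the cone $x'=c_iz'^{\,\delta}$, with the $c_i$ not all equal, or the $m$-fold zero section if $\delta=\infty$. We obtain a morphism $\iota:S\times\Theta\to\widetilde V$.

**Proposition 5.2.** *On $\widetilde V$ we have $\mathrm{inv}\le\mathrm{inv}(S)$. Let $\widetilde S$ be the locus of equality. Then*

1. *$\iota$ induces an isomorphism $H_*(S)[\lambda]=H_*(S\times\Theta)\cong H_*(\widetilde S)$;*
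2. *$\lambda$ is nilpotent on $\widetilde V\setminus\widetilde S$.*

*Proof.* **Step I: the bound.** Let $\tilde\zeta\in\widetilde V$ have $\epsilon=0$, and let $\zeta\in V$ be its image. At each end, $x/z^\delta$ has $m$ finite limits on $\zeta$, not all equal. So $\Sigma(\zeta)$ contains the centre, with the same ends and orders. By maximality it equals the centre. Hence $\zeta\in S$ and $\bar{\mathcal F}=\mathcal F^\zeta$, and $\Sigma(\tilde\zeta)$ lies in the inner chart.

If $t'\ne0$ at an end, the first or second entry of $\mathrm{inv}$ drops. Otherwise, on each bubble the $\bar P_\gamma$ are polynomials in $z'$ of degree at most $\delta|\gamma|$, not all zero. In $\mathbb P^3$ we use instead that a cycle of degree $m$ with an $m$-fold point is a cone. The count in Lemma 4.1 now gives the bound. Equality holds exactly when

* all $t'$ at the ends vanish;
* $\tilde\zeta$ is an $m$-fold section over the curves of the centre;
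* each bubble contains one end, of order $\delta$;
* the inner marked points lie on $\Sigma(\tilde\zeta)$.

**Step II: $\iota$ is bijective.** Suppose equality holds. Subtract the mean from $x'$, and at a smooth end translate the $m$-fold point to the origin. These changes respect the weights. Each $P_\gamma$ on a bubble now has degree at most $\delta|\gamma|$ and vanishes to at least this order. Thus $\tilde\zeta$ is a cone.

The grading by weights on the inner chart splits both the increasing filtration by the $\mathcal G_n$ and the decreasing filtration $\mathcal F^{\tilde\zeta}$. These two filtrations determine it, so the local gradings glue. We obtain a unique isomorphism $\mathcal G\cong\bar{\mathcal G}[\epsilon']$ for which $\tilde\zeta$ is a cone. The inner marked points are fixed by the grading. By (5.2) and Lemma 5.1, our point is isomorphic to $\iota(\zeta,0)$ and has automorphism group $\mathbb G_m$. So $\iota$ is bijective on points of $\widetilde S$ and on their automorphism groups.

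**Step III: $\iota$ is proper.** It suffices to use discrete valuation rings $R$ whose generic point lies in the dense open set $S$. An $R$-point of $\widetilde V$ of this kind projects to an $R$-point $(\zeta,\epsilon)$ of $S\times\Theta$. We must show that its weighted centre $\mathcal F$ is the one attached to $(\zeta,\epsilon)$.

All $m$ sheets have limits in the inner chart. Hence $\epsilon^{-a}\bar\phi(\epsilon^wz')$ is regular, which says that $\bar\phi\in\mathcal F_a$. An isolated smooth $m$-fold point also has its limit in the inner chart, so its coordinate $z_0$ is divisible by $\epsilon^w$. Therefore $\epsilon$, $x-\bar\phi$ and $z-z_0$ generate both filtrations, with the same weights. So $\iota$ is proper and bijective onto $\widetilde S$, which proves (1).

**Step IV: stabilizers.** Suppose the automorphism group of a point of $\widetilde V$ acts on $L$ with infinite image. Then $\epsilon=0$, and a cocharacter of this group gives a splitting $\mathcal G\cong\bar{\mathcal G}[\epsilon']$. The cycle is invariant, hence a cone, and the inner marked points are fixed. By Step I the point lies in $\widetilde S$.

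Thus, on each stratum of a stratification of $\widetilde V\setminus\widetilde S$ by gerbes, a power of $L$ descends to an algebraic space. This proves (2). ∎

## 6. The fixed locus

**Proposition 6.1.** *For $0\le c\le\infty$, the statements $\mathbf A(m-1)$ and $\mathbf L(m,c)$ imply $\mathbf A(m,c)$.*

*Proof.* For $c=\infty$, start with a relatively ample $\mathcal H$. We argue by induction on the maximum of $\mathrm{inv}$, simultaneously for all families, line bundles $\mathcal H$ and open sets $V$. If the maximum is zero, then $\Sigma$ is empty and $\mathbf A(m-1)$ applies. Otherwise we use Section 5. The restrictions in $\mathbf A(m,c)$ pass from $V$ to $\widetilde V$, because the $m$-fold curves in $W$ map isomorphically to subcurves of the centre.

**Step I: reduction to a torsion statement.** Lemma A.1 resolves the twisted points. It gives an ordered nodal threefold $W^\sharp\to B^\sharp$ and an open set of cycles $V^\sharp$, proper over $\widetilde V$, with unchanged $m$-fold loci. Choose $\xi^\sharp\in A_*(B^\sharp)$ which pushes forward to $[B]$ over $\epsilon\ne0$. Let $\Omega$ be the pushforward to $\widetilde V$ of its defect. Then $\Omega|_V$ is the defect of $X$.

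By induction, $\Omega$ vanishes off $\widetilde S$. By Proposition 5.2(1), we have $\Omega=\iota_*\theta$ with $\theta\in H_*(S)[\lambda]$. By Proposition 5.2(2), $\iota_*$ becomes an isomorphism after inverting $\lambda$. Since $H_*(S)[\lambda]$ has no $\lambda$-torsion, it suffices to show that a power of $\lambda$ kills $\Omega$.

**Step II: localization on the base.** The class $\lambda\xi^\sharp$ is supported over $\widetilde B_0=\{\epsilon=0\}$. On $\widetilde B_0$, consider the vector bundles of sections of $\mathcal G_n$ for $n\le n_0$, twisted by a sufficiently ample line bundle. Multiplication by $\epsilon'$ makes each a subbundle of the next, up to a twist by $L$. Let $U\to\widetilde B_0$ be the affine bundle of choices of complements. Pullback to $U$ is injective on homology.

Automorphisms act trivially on $\bar{\mathcal G}$, because $B$ is an algebraic space. So the stabilizers of $U$ inject into $\mathbb G_m$. They equal $\mathbb G_m$ on the closed locus where the complements define a splitting $\mathcal G\cong\bar{\mathcal G}[\epsilon']$ fixing the inner marked points. This locus is $J\times B\mathbb G_m$ for an algebraic space $J$, and $\lambda$ is nilpotent on its complement.

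After multiplying by a power of $\lambda$, we may therefore replace $\xi^\sharp$ by a class on the preimage $T$ of $J\times B\mathbb G_m$ in $B^\sharp\times_{\widetilde B}U$.

Over $J$, the inner part of $W$ is the weighted normal cone of the centre. The group $\mathbb G_m$ acts on it with weights $(a,a,w)$, and acts trivially on the outer part. The structure group of each bubble is an extension of $GL_2\times\mathbb G_m$ or $GL_3$ by a unipotent group. After proper surjective base changes and affine bundles, we may assume that $J$ is smooth, that the ends and connected curves are numbered, and that each bubble is associated to a $\mathbf T$-torsor.

Once $\lambda$ is inverted, the homology of the cycle space over $T$ is that of the preimage of the fixed cycles of $W_J$. A fixed cycle is determined by its outer part. It is the $m$-fold zero section over the curves, and a cone in each bubble.

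**Step III: cutting.** We apply the degeneration formula at the inner nodes which carry an end, and at the far divisors of the ends of integer order. This cuts off families of local curves and pairs of types (a) and (c) in Theorem 3.1.

Now consider an end of fractional order $\delta=k+\rho$, with $k\in\mathbb N$ and $0<\rho<1$. In the product of its orbifold line with $\mathbb A^1$, blow up the point $z'=0$ of the central fibre. Pull back $\mathcal O(\rho)^{\oplus2}$, and twist by $k$ times the strict transform of $\{z'=0\}$. This is an equivariant degeneration
$$\mathrm{Tot}(\mathcal O(\delta)^{\oplus2})\ \rightsquigarrow\ \mathrm{Tot}(\mathcal O(k)^{\oplus2})\cup\mathrm{Tot}(\mathcal O(\rho)^{\oplus2}).$$
Any marked points or relative divisor at $z'=0$ go to the first component. The degeneration is trivial near the twisted point, so it applies to $W^\sharp$ as well. The weight on the new divisor is $a-kw>0$. The fixed cycles are still determined by their outer parts, so they form a constant family and the localized classes do not change. We cut off the first component, which is of type (a).

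Let $Y$ be what remains of $W^\sharp$. It consists of the outer part and the bubbles of degree $\rho$, with twisted points resolved. It has one relative divisor for each end. In each theory, the localized class of $W^\sharp$ is a relative class of $Y$. Its boundary condition is obtained by contracting the states of the pieces cut off. These states match, by $\mathbf L(m,c)$ and Lemma 3.2.

**Step IV: the remaining piece.** Forget the relative divisors of $Y$. We claim that our fixed cycles have multiplicity less than $m$ everywhere on $Y$. This holds on the outer part, and over the twisted points by Lemma A.1. It holds on the far divisors, and on the bubbles away from their origins, because the $m$ far points are not all equal.

At the origin of a bubble of degree $\rho$, the sheets are $c_iz'^{\,\rho}$ with some $c_i\ne0$. The multiplicity there is
$$\#\{i:c_i=0\}+\rho\cdot\#\{i:c_i\ne0\}<m .$$
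So $\mathbf A(m-1)$ applies to $Y$ on an open neighbourhood of these cycles, with arbitrary further marked sections. By Lemma 3.3, the relative classes of $Y$ match. The localized defect therefore vanishes, as required in Step I. ∎

## 7. Local curves

### 7.1. Degree one

**Lemma 7.1.** *The statement $\mathbf L(1,c)$ holds for all finite $c$.*

*Proof.* We may take $J$ smooth and connected. Splitting off a cap at each marked section reduces us to the case without insertions. In degree one there is only one boundary condition. Let $\pi:C\to J$ be the projection.

A fixed stable pair is an effective divisor $A$ in the smooth locus of an expansion of $C$. As in [Mon, §8.2], the fixed locus has relative virtual dimension $\deg A$. Its virtual normal bundle is $R\pi_*N-H^0(\det N|_A)$.

A fixed stable map is a degree one map $f$ to an expansion of $C$. If its genus exceeds that of $C$ by $h$, the relative virtual dimension is $2h$. The virtual normal bundle is $R\pi_*N-H^0(N\otimes R^1f_*\mathcal O)$, and the second term is a vector bundle of rank $2h$.

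In both theories, each coefficient is therefore $e(-R\pi_*N)$ times a degree zero element of $H^*(J)[\lambda]$. Such an element is a number, which can be computed at one point of $J$. There the degeneration formula reduces the claim to smooth local curves [BP, OP, MPT]. ∎

### 7.2. Twisting

**Proposition 7.2.** *For $m\ge2$ and finite $c\ge1$, the statement $\mathbf A(m,c-1)$ implies $\mathbf L(m,c)$.*

*Proof.* Take $J$ smooth and connected, and split the bundles $N|_{e_j}$ by the splitting principle. Put $N_h=N(h\,e_1)$. Consider the absolute theory of $\mathrm{Tot}(N_h)$ over $J\times B\mathbb G_m$. Use the given insertions, together with those required by Lemma 3.3, placed at the origins of the fibres over the $e_j$. Their total degree is bounded independently of $h$. The marked sections remain equal or disjoint.

A cycle of degree $m$ has all multiplicities at most $m$. Suppose it is not an $m$-fold section of $N_h$. Then the curves of $\Sigma$ map isomorphically to a proper subcurve of $C$. Their degree is at most $c-1$, and each connected curve has an end because $C$ is connected. By $\mathbf A(m,c-1)$, the defect is supported on the closed locus of $m$-fold sections.

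Since $h^0(N_h)\le h^0(N)+2h$ on every fibre, this locus has dimension at most $2h+O(1)$. The defect has dimension $2mh+O(1)$. It therefore vanishes for large $h$.

After localization, the class of the origin of a fibre is an invertible multiple of the class of the fibre. Lemma 3.3 shows that the relative classes of $\mathrm{Tot}(N_h)$ match. Finally, $\mathrm{Tot}(N)$ degenerates at $e_1$ to the union of $\mathrm{Tot}(N_h)$ and $\mathrm{Tot}_{\mathbb P^1}(\mathcal O(-h)^{\oplus2})$. The states of the second piece match by Lemma 3.2. ∎

### 7.3. Marked points

**Proposition 7.3.** *If $\mathbf L(m,c)$ holds for all finite $c$, then $\mathbf L(m)$ holds.*

*Proof.* **Step I.** Suppose the marked sections are equal or disjoint. Only the case $k=0$ is missing. If there is a marked section, we split off a cap there, which makes it relative.

If there is none, change base to $C$ and take the diagonal section. After a logarithmic blow-up, the values of $z_+$ along this section belong to the chain ordering the lengths. The section then lies in the smooth locus of the subdivided curve, which has the same classes. We split off a cap with no insertion there.

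**Step II.** In general we use induction on the number of distinct marked sections, and then on the number of sets of sections with a common point. Take $J$ integral. Let $I$ be a maximal set of at least two distinct sections with a common point. After blowing up $J$, their coincidence scheme is a Cartier divisor $J_0=\{s=0\}$. Put
$$\widetilde J=[\{s=\eta s'\}/\mathbb G_m],$$
where $\eta$ and $s'$ have opposite weights. Blow up the common point of these sections in $C$ over $\{\eta=0\}$, and pull back $N$. By maximality, no other section meets the centre. All sections lift to the smooth locus. Order the new family by a modification of $\widetilde J$, and push its defect forward to $\widetilde J$.

Over $s'\ne0$ the sections in $I$ have no common point, so the defect vanishes there by induction. It is thus the pushforward of a class $\theta$ on $\{s'=0\}=J_0\times\Theta$. Over this divisor the sections in $I$ coincide, so the Gysin restriction of the defect also vanishes by induction. This restriction is $(c_1(\mathcal O(J_0))-v)\,\theta$, where $v$ is the equivariant parameter of $\Theta$. Multiplication by this class is injective on $H_*(J_0)[v]$, so $\theta=0$. Restricting to $\{\eta\ne0\}=J$ finishes the proof. ∎

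## 8. The correspondence

**Theorem 8.1.** *For every ordered nodal threefold, the series $\mathsf{PT}$ and $\mathsf{GW}$ match on every open set of cycles of finite type.*

*Proof.* Multiplicities are bounded on such a set, so it suffices to prove $\mathbf A(m)$ for all $m$. The statement $\mathbf A(0)$ concerns the empty cycle, where both classes equal $\xi$.

Assume $\mathbf A(m-1)$. The statement $\mathbf L(m,0)$ is vacuous. For $m\ge2$, Propositions 6.1 and 7.2 give
$$\mathbf L(m,0)\Rightarrow\mathbf A(m,0)\Rightarrow\mathbf L(m,1)\Rightarrow\mathbf A(m,1)\Rightarrow\mathbf L(m,2)\Rightarrow\cdots$$
For $m=1$ we use Lemma 7.1 instead. In both cases $\mathbf L(m,c)$ holds for all finite $c$. Proposition 7.3 gives $\mathbf L(m)$, and Proposition 6.1 with $c=\infty$ gives $\mathbf A(m)$. ∎

A smooth family is ordered, so Theorem 1.1 follows.

*Proof of Corollary 1.2.* Change base to the $\ell$-th fibre power of $X$, and use the tautological sections. Apply Theorem 1.1 to its fundamental class. Cap with $\gamma$, and push forward to $B$ from the space of cycles of class $\beta$, which is proper over $B$. On the Gromov–Witten side, the term of a set partition restricts $\gamma$ to the corresponding diagonal and multiplies by the entries of $\widetilde{\mathsf K}$. It then inserts the result along the diagonals of the new markings. This is the rule of [Pan, §5]. ∎

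*Proof of Corollary 1.3.* For smooth $B$, capping with $[B]$ identifies Pardon's bivariant homology of $Z(X/B)\to B$ with the homology of $Z(X/B)$. A compactly supported constraint is supported in an open subset of finite type. Apply Theorem 1.1 with $\ell=0$. ∎

## Appendix A. Resolution of twisted points

We keep the notation of Section 5. After dividing by the subgroup which fixes $\hat x$ and renaming coordinates, a twisted point has an orbifold chart
$$\big(\mathbb A^2_x\times\{z_+z_-=t\}\big)/\mu_r ,$$
with weights $(b_+,b_+,1,-1)$, where $0<b_+<r$ is prime to $r$. Put $b_-=r-b_+$. Multiplicities and orders at the point are computed in this chart.

**Lemma A.1.** *There are a base $B^\sharp\to\widetilde B$, an ordered nodal threefold $W^\sharp\to B^\sharp$ with a morphism to $W\times_{\widetilde B}B^\sharp$, and an open set $V^\sharp\subset Z(W^\sharp/B^\sharp)$, such that:*

1. *the morphism is an isomorphism away from the twisted points, and over them the cycles of $V^\sharp$ have multiplicity less than $m$;*
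2. *pushforward of cycles gives a proper map $V^\sharp\to\widetilde V$ of Deligne–Mumford type;*
3. *over $\epsilon\ne0$, the map $B^\sharp\to B$ is projective and surjective, and $V^\sharp$ is the preimage of $V$.*

*Proof.* We first treat one twisted point, forming a section over $\{t=0\}$. A cycle through it has a *type* $(k,\rho_+,\rho_-)$, where $k<m$ is its multiplicity and
$$\rho_\pm=\min\big(b_\pm,\ \min_i\operatorname{ord}_{z_\pm}\phi_i\big).$$
There are finitely many types. Order them by $k$, then by $\rho_++\rho_-$, then by $\rho_+$. Let $V_0$ be an open set of cycles with types at most $(k,\rho_+,\rho_-)$, and let $S_0$ be the closed locus of this type.

**Step I: one modification.** Choose $a$ such that $w_\pm=a/\rho_\pm$ are integers. Change base to $[\{t=\eta^{w_++w_-}t'\}/\mathbb G_m]$. Give $\eta,x,z_\pm$ the weights $1,a,w_\pm$. An equivariant change of chart alters $x$ by an element of $(x,z_+^{b_+},z_-^{b_-})$. Since $\rho_\pm\le b_\pm$, this weighted centre is intrinsic.

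Perform the construction of §5.2. The inner chart contains a twisted point of the original kind. The far divisor on the side $\pm$ contains a twisted point unless $\rho_\pm=b_\pm$, in which case $x/z_\pm^{b_\pm}$ is invariant. Let $\widehat V$ be the open set of cycles over $V_0$ which have degree $k$ on the inner part when $\eta=0$. Those with $\eta=0$ lie over $S_0$.

**Step II: properness.** Near $S_0$, let $f$ run over the coefficients of $z_\pm^j$ in $P_\gamma$ with $j<\rho_\pm|\gamma|$. Then $S_0$ is defined by $t=f=0$. The corresponding coefficients $f'$ in the inner chart satisfy
$$f=\eta^{\,a|\gamma|-jw_\pm}f' .$$
Before taking the quotient by $\mathbb G_m$, a point of $\widehat V$ is determined by its image in $V_0$ and by $(\eta,t',f')$. If these data converge, the power sums are bounded in all charts, so the cycles converge. These data therefore define a proper injective map.

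Remove the closed locus $t'=f'=0$, and call the result $V_1$. The coordinates $(t',f')$ have weights of one sign. Where one of them is invertible, $\eta$ is integral over the other coordinates. So $V_1$ is locally finite over the product of $V_0$ with a weighted projective stack. Hence $V_1\to V_0$ is proper. It is an isomorphism away from $S_0$.

**Step III: termination.** Take a cycle of $V_1$ with $\eta=0$. Its multiplicities over the original twisted point are at most $k$. On a side with $\rho_\pm<b_\pm$, its far points are not all at the origin. So it has multiplicity less than $k$ at the new twisted point on that side.

Suppose it still has multiplicity $k$ at the inner twisted point. Then $t'=0$. On a side with $\rho_\pm<b_\pm$, the $P_\gamma$ are polynomials of degree at most $\rho_\pm|\gamma|$, not all zero. So both truncated orders are at most $\rho_\pm$. One is strictly smaller, because $f'\ne0$. Thus the type drops.

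We run through all types in decreasing order. At the end no cycle meets the inner twisted point, and we delete it. We then repeat the procedure at the new twisted points, where the bound on $k$ is smaller. This terminates.

**Step IV: gluing.** Étale locally near $\{\epsilon=0\}$, the twisted points of $W$ form disjoint sections. The procedure is canonical at each of them and trivial over $\epsilon\ne0$. The fibre product of the resulting modifications therefore descends to an algebraic stack $B'\to\widetilde B$.

Adjoin all the parameters $\eta$ and $t'$ to its logarithmic structure. Let $B^\sharp\to B'$ be a logarithmic blow-up which has a global chart and orders the lengths. The relative automorphisms of $B'$ act faithfully on the line bundles of the parameters $\eta$. The chart therefore gives a representable map $B^\sharp\to\widetilde B\times\Theta^n$, so $B^\sharp$ is a quotient stack. ∎
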